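\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bt}{\mathbf t}
\newcommand{\bc}{\mathbf c}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tL}{\widetilde L}
\newcommand{\age}{\operatorname{age}}
\newcommand{\ord}{\operatorname{ord}}
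\newcommand{\rank}{\operatorname{rank}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\inv}{\mathrm{inv}}

\begin{document}

\title{Equivariant Floer Theory and Quantum $D$-modules of GIT Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Iritani identified the equivariant Floer cohomology of a nef toric
complete intersection with its quantum $D$-module. We prove such an
isomorphism for every GIT quotient of a smooth projective variety by a
connected reductive group, provided that semistable points are stable.
There is no condition on the first Chern class, and the quotient may be
an orbifold. The main step is a proof of the reduction conjecture of
Iritani and Sanda, together with its extension to non-abelian groups,
orbifolds and twisted theories.
\end{abstract}

\maketitle

\section{Introduction}

Givental \cite{Gi1} predicted that the quantum $D$-module of a symplectic
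manifold is the $S^1$-equivariant Floer cohomology of its loop space.
Iritani \cite{Ir1} made this rigorous for a toric manifold with a sum of
nef line bundles. He constructed a $D$-module $FH^*$ from polynomial loops
and embedded it into cohomology-valued series by a localization map $\Xi$.
When the first Chern class is nef, he identified it with the quantum
$D$-module by the mirror theorem \cite{Gi2}. The condition on the first
Chern class was removed in \cite{Ir2}. The construction depends on the
fact that a toric manifold is the quotient of a vector space by a torus.

In this paper we replace the vector space by any smooth projective variety
$X$, and the torus by any connected reductive group $G$. We assume only
that $X^{ss}=X^s$, and put $Y=[X^s/G]$. Let $T$ be a maximal torus. We
define $FH^*$ from the $T$-equivariant quantum $D$-module of $X$, by taking
coinvariants for an affine Weyl group and completing along an action
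filtration. The main result, Theorem \ref{thm:main}, is that
\emph{$FH^*$ is isomorphic to the quantum $D$-module of $Y$, pulled back by
a mirror map}. All of the cohomology of $Y$ is included, with odd classes
and twisted sectors.

The mirror theorem which this requires is Theorem \ref{thm:reduction}:
\emph{a discrete Fourier transformation maps the $G$-equivariant Givental
cone of $X$ to the Givental cone of $Y$}. For a torus acting freely on
$X^s$, this is the reduction conjecture of Iritani and Sanda \cite{Ir5}.
Formulas of this kind were known for projective and toric bundles
\cite{Br,IK,Ko}, for the $\C^*$-quotients used in the study of blow-ups and
flips \cite{Ir4,GYY}, and for partial flag bundles \cite{CKo}. For
quotients of affine varieties they come from quasimap theory
\cite{CK,CCK,Zh,We}.

Two other lines of work treat general quotients. Woodward \cite{Wo}
constructed a quantum Kirwan map by counting gauged maps. His localized
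adiabatic limit theorem is a close relative of Theorem
\ref{thm:reduction}, with a gauged potential in place of the Fourier
transform. Gonz\'alez \cite{Go} recently showed that the linearized quantum
Kirwan map turns shift operators of central cocharacters into Novikov
monomials. We use no gauged maps, and Theorem \ref{thm:main} also
determines all the relations. On the symplectic side, Teleman \cite{Te}
conjectured that $QH^*(Y)$ is the gauged quantum cohomology of $X$.
Pomerleano and Teleman \cite{PT} outline a proof for monotone $X$ with the
anticanonical linearization; the isomorphism is multiplicative when the
action is free. Without monotonicity they announce a description by
symplectic cohomology with supports, conditional on foundations of
equivariant Floer theory. Theorem \ref{thm:main} is an algebro-geometric
counterpart of that description, for $D$-modules.

The proof measures the failure of the Fourier transform to lie on the cone
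by a series which we call the defect. We realize $Y$ as a fixed component
of a master space, in the sense of Thaddeus \cite{Th}. The key point is
that the leading defects of all the fixed components are restrictions of
one equivariant cohomology class. A count of degrees in the equivariant
parameter then forces them to vanish. The localization method goes back to
Givental and Brown \cite{Gi2,Br}. The idea of using shift operators instead
of recursion relations is due to Iritani \cite{Ir3}. We need shifts by
rational cocharacters, which appear for toric stacks in \cite{CCIT3}.

Section 2 collects known facts. Section 3 introduces the shift operators
and the Fourier transformation. Section 4 proves the reduction theorem,
Section 5 constructs $FH^*$ and proves the main theorem, and Section 6
gives two examples. We work in genus zero and with numerical curve classes.
As in \cite{Ir1}, Floer cohomology means an algebraic model, which we do
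not compare with analytic Floer theory. We do not treat general
non-compact $X$.

\section{Quantum Cohomology and $D$-modules}

\subsection{Definitions and Notation}

Cohomology has complex coefficients, and signs for odd classes are
understood. Let $Z$ be a Deligne--Mumford stack which is a GIT quotient of
a smooth projective variety without strictly semistable points. This
includes the variety itself. Let a torus $K$, possibly trivial, act on $Z$
through a commuting action on the variety. We regard $H_K^*(\mathrm{pt})$ as
the ring $\C[\fk]$ of polynomials in $\xi\in\fk$, with $c_1(\C_\chi)=\chi$.
Fix an ample $K$-linearized $\Q$-line bundle $L$.

Let $N_1^K(Z)$ be the dual of the rational span of the equivariant first
Chern classes of line bundles. It contains the space $N_1(Z)$ of curve
classes. The {\bf order} of $q^\beta$ is $|\beta|=L\cdot\beta$. For a vector
space $H$, let $H\{q\}$ be the space of series $\sum h_\beta q^\beta$ with
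finitely many terms below any given order. We push exponents forward along
order-preserving linear maps without comment. A series is {\bf small} if
each term has positive order, or has exponent $0$ and positive degree in
auxiliary formal variables.

A localized equivariant class is {\bf regular} if it lies in the
localization of $H_K^*(\,\cdot\,)[\hbar]$ at the elements $\hbar+\chi$,
$\chi\in\fk_\Q^*$. Thus we may divide by $\hbar$, but not by a character.
We write $[f]_+$ for the polynomial part of the expansion of a regular
class $f$ at $\hbar=\infty$. A series is regular if its coefficients are.

Let $IZ$ be the inertia stack, and let $\phi_a,\phi^a$ be dual bases of
$H_K^*(IZ)$ for the pairing $\int_{IZ}\phi\cup\inv^*\phi'$. For
$\bt\in H_K^*(IZ)[\hbar]$ put
\[
\cJ_Z(\bt)=\hbar+\bt(\hbar)+\sum_{n,d,a}\frac{q^d}{n!}
\Big\langle \bt(-\psi),\dots,\bt(-\psi),\frac{\phi_a}{\hbar-\psi}
\Big\rangle_{0,n+1,d}\phi^a .
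\]
We use the virtual classes of \cite{AGV} and the cotangent classes of the
coarse curve. The dependence on $\bt$ is formal: the part of degree $n$ is
an $n$-linear function, and any small series can be substituted for $\bt$.

The series $\cJ_Z$ is regular. Indeed, each correlator lies in
$\C[\fk](\!(\hbar^{-1})\!)$. By virtual localization \cite{GP} it becomes a
polynomial in $\hbar$ after multiplication by factors $\hbar+\chi$.

The values of $\cJ_Z$ on small series form the {\bf Givental cone} of $Z$.
If $f-\hbar$ is small and regular, we define the {\bf defect} of $f$ to be
$f-\cJ_Z([f]_+-\hbar)$. It vanishes exactly when $f$ is on the cone.

For an equivariant line bundle $D$, put
\[
\partial_Dq^\beta=(D\cdot\beta)q^\beta,\qquad P_D=c_1(D)+\hbar\partial_D .
\]
We use the following properties of the cone; see \cite{Gi3},
\cite[\S8]{CG}, \cite[Appendix B]{CCIT1} and \cite[Lemma 2.7]{IK}.
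\begin{enumerate}
\item[(C1)] The operator $M_Z(\tau)\colon\phi\mapsto\partial_\phi\cJ_Z(\tau)$
is unitary for the pairing $(f(-\hbar),f'(\hbar))$. Each tangent space to
the cone is the image under $M_Z(\tau)$ of the series with coefficients in
$H_K^*(IZ)[\hbar]$, for a unique small $\tau$ independent of $\hbar$.
Moreover
\[
M_Z(\tau)^{-1}P_DM_Z(\tau)=\hbar\partial_D+(c_1(D)+\partial_D\tau)*_\tau .
\]
We call $H_K^*(IZ)[\hbar]\{q\}$ with these operators the {\bf quantum
$D$-module pulled back by $\tau$}.
\item[(C2)] Let $f$ be a family of points on the cone. Let $P_\alpha$ be
polynomials in $\hbar$, the $P_D$, and $\hbar$ times derivatives in the
parameters of the family. Then $\exp(\sum x_\alpha P_\alpha/\hbar)f$ is on
the cone, where the $x_\alpha$ are new formal variables.
\end{enumerate}

\subsection{Twisted Theories}

Let $N=\sum_wN_w$ be a virtual equivariant bundle, graded by nonzero
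rational numbers $w$. Let $\cJ^N_Z$ be the series of the theory twisted by
$N$ and the multiplicative class $\prod(\rho+w\lambda)^{-1}$, where $\rho$
runs over the Chern roots of the $N_w$. We always expand in $\lambda^{-1}$.
Let $\cJ_Z^{\bc}$ be defined in the same way from
$\bc=\prod(1+\rho/w\lambda)^{-1}$; here $\lambda^{-1}$ counts as a formal
variable. Each theory has its cone and its defect. Orbifold Riemann--Roch
gives
\begin{equation}\label{eq:R}
\cJ^N_Z(R\bt)=R\cJ_Z^{\bc}(\bt),\qquad
R(q^\beta\phi)=\prod_w(w\lambda)^{-c_1(N_w)\cdot\beta-\age(N_w)}q^\beta\phi .
\end{equation}
The age is taken on the component of $IZ$ supporting $\phi$, and we fix a
logarithm of each $w\lambda$.

Put $s_w(x)=-\log(1+x/w\lambda)$ and
$b_w=\sum_{m\ge0}\frac{B_m}{m!}(-\hbar)^{m-1}s_w^{(m-1)}$, where $B_m$ are
the Bernoulli numbers and $s_w^{(-1)}$ is the primitive vanishing at $0$.
Then
\begin{equation}\label{eq:bernoulli}
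b_w(x-\hbar)-b_w(x)=s_w(x).
\end{equation}
The quantum Riemann--Roch theorem \cite{CG,Ts}, in the form given in
\cite{CCIT1}, says that the $\bc$-twisted cone is obtained from the
untwisted one by multiplication by
\begin{equation}\label{eq:Delta}
\Delta=\prod_\rho\exp b_w(\rho-a\hbar).
\end{equation}
Here the inertia element acts on the root $\rho$ by $e^{2\pi ia}$, with
$0\le a<1$.

The next lemma is also standard \cite{Br,CCIT2,FL}.

\begin{lemma}\label{lem:loc}
Let $\sigma\in\fk_\Q$ be nonzero, and let $F$ be a component of its fixed
locus. Choose a rational splitting $\fk=\fk'\oplus\C\sigma$, with coordinate
$\lambda$ on the second summand, and grade the normal bundle $N_F$ by
$\sigma$. After expansion in $\lambda^{-1}$,
\[
\cJ_Z(\bt)|_{IF}=\cJ_F^{N_F}(\bt_F),\qquad
\bt_F=\bt|_{IF}+\text{terms of positive order}.
\]
\end{lemma}

\begin{proof}
Apply virtual localization for $\sigma$. Suppose that the last marking lies
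on a component which is not mapped into the fixed locus. Then $\psi$ has
nonzero weight, so every coefficient of the expansion of $1/(\hbar-\psi)$ is
polynomial in $\hbar$. Let $\bt_F$ be $\bt|_{IF}$ plus these contributions.
Any other fixed map consists of a stable map to $F$, which carries the last
marking, with maps of the first kind attached. Smoothing the attaching
nodes gives the insertions $\bt_F(-\psi)$. The remaining normal directions
give the twist by $N_F$.
\end{proof}

\subsection{Stability}

For a component $F$ of $Z^K$, let $\mu_F\in\fk_\Q^*$ be the weight of $L$
on $F$. For $l\in\fk_\Q$, let $\mu(x,l)$ be the weight of $l$ on $L$ at
$\lim_{s\to0}l(s)x$. The stratification by attracting sets is equivariantly
perfect \cite{Ki}, and this gives the following facts. The module
$H_K^*(Z)$ is free over $\C[\fk]$ and injects into $H_K^*(Z^K)$. If
$h\in H_K^*(Z)$ vanishes on every $F$ with $\mu_F(l)>c$, then
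\begin{enumerate}
\item[(M1)] $h$ vanishes on the open set $\{x:\mu(x,l)>c\}$;
\item[(M2)] if $K$ has rank one, $l\ne0$ and $\mu_F(l)=c$, then $h|_F$ is
divisible by the Euler class of the part of $N_F$ on which $l$ has negative
weight.
\end{enumerate}

Let a connected reductive group $G$ act on a smooth projective variety $X$,
with ample linearization $L$. Let $T$ be a maximal torus and $\cW$ the Weyl
group. By the Hilbert--Mumford criterion, $x$ is stable if and only if
$\mu(gx,l)>0$ for all $g\in G$ and all nonzero $l\in\ft_\Q$. It is
semistable if the weak inequalities hold. Only finitely many sets of
components of $X^T$ can be met by the closure of a $T$-orbit. Hence all
points of $X^s$ remain $T$-stable for every $T$-linearization in a fixed
neighborhood of $L$. For the same reason, the semistable locus of $L+bD$ is
independent of $b$ for large $b$.

\begin{lemma}\label{lem:kempf}
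Let $K$ act on $(X,L)$ and commute with $G$. Suppose that $x$ is fixed by
$(g,\gamma)\in T\times K$. Then $x$ is $G$-semistable if and only if it is
semistable for the connected centralizer $G_g$. The same holds for a
rational cocharacter in place of $(g,\gamma)$.
\end{lemma}

\begin{proof}
If $x$ is $G$-unstable, its optimal parabolic subgroup \cite{Ke} is
normalized by $g$ and so contains $g$. Every maximal torus of this parabolic
contains a destabilizing cocharacter. Choose one which contains $g$. The
converse is clear.
\end{proof}

\section{Shift Operators and Fourier Transformation}

\subsection{Shifts by Rational Cocharacters}

Let $k\in\fk_\Q$ and $\gamma=e^{-2\pi ik}\in K$. Let $Z^\gamma$ be the stack
of points $x$ with an isomorphism $\gamma x\cong x$. Thus $Z^1=IZ$, and for a
variety $Z^\gamma$ is the fixed locus. On $Z^K$ the cocharacter $k$ supplies
such an isomorphism. This identifies the $K$-fixed locus of $Z^\gamma$ with
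$IZ^K$.

Let $E$ be a virtual equivariant bundle on $Z^K$. On $IZ^K$, consider its
equivariant Chern roots $\rho$, each with a $k$-weight $\rho(k)$ and an
inertia eigenvalue $e^{2\pi ia}$. Put
\[
\Gamma_k(E)=\prod_\rho
\frac{\prod_{c\le0}(\rho+c\hbar)}{\prod_{c\le\rho(k)}(\rho+c\hbar)},
\qquad c\in\rho(k)-a+\Z .
\]
For a component $F$ of $Z^K$, let $s_F(k)\in N_1^K(Z)$ assign to a line
bundle its $k$-weight on $F$. Then $|s_F(k)|=\mu_F(k)$. For a series $f$ of
classes on $IZ$, define a series $\cS_kf$ of localized classes on $Z^\gamma$
by
\[
(\cS_kf)|_{IF}=q^{s_F(k)}\,\Gamma_k(N_F)\,f|_{IF}(\xi+k\hbar).
\]
For a variety and integral $k$, the next proposition is due to Iritani
\cite{Ir3}. We follow his proof, with an orbifold line as the base.

\begin{proposition}\label{prop:shift}
$(1)$ The series $\cS_k\cJ_Z(\bt)$ is regular.

$(2)$ If $Z$ is a variety, then $\cS_kM_Z(0)=M_k\bS_k$, where
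\[
\bS_k\colon H_K^*(Z)[\hbar]\{q\}\longrightarrow H_K^*(Z^\gamma)[\hbar]\{q\}
\]
is bijective and $M_k$ is the identity plus terms of positive order. If $k$
is integral, then $M_k=M_Z(0)$.
\end{proposition}

\begin{proof}
(1) Replace $K$ by a finite cover which acts trivially on $Z^K$. Choose
$m>1$ with $mk$ integral, and put
\[
\mathcal E=[(Z\times(\C^2\setminus0))/\C^*],\qquad
s\cdot(x,y_0,y_1)=(s^{mk}x,s^my_0,sy_1).
\]
This is a bundle over $\PP(m,1)$. Over $0=\{y_0=0\}$ lies $Z$, and over
$\infty=\{y_1=0\}$ lies $[Z/\Z_m]$. Let a rotation group scale $y_1$ with
weight $-\hbar/m$. It fixes $[Z/\Z_m]$ and has tangent weight $\hbar$ at
$0$. The equivariant parameter on the fiber over $0$ is $\xi+k\hbar$.

Consider genus zero twisted stable maps to $\mathcal E$, of degree one over
the base, whose last marking lies in the sector of $e^{2\pi i/m}\in\Z_m$.
Their classes $\beta$ are measured by $\mathcal E\to[Z/K]$. In the
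rotation-fixed locus, let $\mathcal B$ be the part where the last marking
lies on the horizontal component. It is open and closed, since it is the
part where the last cotangent line has nonzero weight. All other components
and markings lie over $0$. For $\phi\in H_K^*(Z^{\gamma^{-1}})$ consider
\begin{equation}\label{eq:B}
\sum_{n,\beta}\frac{q^\beta}{n!}\int_{[\mathcal B]^{\rm vir}}
\frac{\mathrm{ev}_{n+1}^*\phi\,\prod_{j=1}^n\mathrm{ev}_j^*\bt(-\psi_j)}
{e(N^{\rm vir})}.
\end{equation}
The stack $\mathcal B$ is proper and $N^{\rm vir}$ has nonzero rotation
weights. So the coefficients of \eqref{eq:B} lie in
$\C[\fk](\!(\hbar^{-1})\!)$.

Now localize with respect to $K$. The horizontal component lies in
$F\times\PP(m,1)$ for some $F$ and has class $s_F(k)$. It is determined by a
point of $F$ and the monodromy at $0$, so these components form the stack
$IF$. A root $\rho$ of $N_F$ gives a line bundle on the component, of degree
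$\rho(k)$ and with age $a$ at $0$. The weights of its $H^0$ and $H^1$ are
$\rho+c\hbar$ with $c\in\rho(k)-a+\Z$, in the ranges $0\le c\le\rho(k)$ and
$\rho(k)<c<0$ respectively. Hence $N_F$ contributes $\Gamma_k(N_F)$ divided
by the Euler class of the normal bundle of $IF$ in $Z^\gamma$.

The part over $0$ contributes $\hbar^{-1}\cJ_Z(\bt)|_{IF}(\xi+k\hbar)$. Here
$\hbar^{-1}$ comes from moving the node and $(\hbar-\psi)^{-1}$ from
smoothing it, while the unstable cases give $\hbar+\bt$. At a node of order
$r$, the factor $r$ from smoothing converts the diagonal of the rigidified
inertia stack into $\sum\phi_a\otimes\phi^a$ \cite{AGV}. Thus \eqref{eq:B}
equals $\hbar^{-1}(\phi,\cS_k\cJ_Z(\bt))$.

As rational functions of $\hbar$, the coefficients have denominators which
are products of factors $\hbar+\chi$. Clearing these in
$\C[\fk](\!(\hbar^{-1})\!)$ shows that the coefficients are regular. Since
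the pairing is perfect over $\C[\fk]$, this proves (1).

(2) Write $\bar f(\hbar)=f(-\hbar)$. Let $M_{\pm k}$ be the blocks of
$M_{[Z/\Z_m]}(0)$ on the sectors of $e^{\mp2\pi i/m}$. Integrate over the
whole space of two-pointed maps as above. At the first marking insert the
push-forward of a class $\phi'$ on the fiber over $0$, and at the second
insert $\phi$. The result is polynomial in $\xi$ and $\hbar$. Localization
now also produces two-pointed bubbles in $[Z/\Z_m]$. The normal bundle of
this fiber has no cohomology on them. So the result equals
\[
(\overline{M_{-k}\phi},\ \cS_kM_Z(0)\phi')=(\phi,\ M_k^{-1}\cS_kM_Z(0)\phi').
\]
Hence $\bS_k=M_k^{-1}\cS_kM_Z(0)$ has polynomial coefficients.

A root $\rho$ contributes $\rho/(\rho+\rho(k)\hbar)$ to
$\overline{\Gamma_{-k}}\,\Gamma_k$ if $\rho(k)\in\Z$, and
$1/(\rho+\rho(k)\hbar)$ otherwise. By localization,
\[
(\overline{\cS_{-k}f},\cS_kf')_{Z^\gamma}=(\bar f,f')_Z(\xi+k\hbar).
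\]
By unitarity the same identity holds for $\bS_{\pm k}$. The source and target
of $\bS_k$ are free of the same rank, so its matrix is invertible. For
integral $k$ we have $[Z/\Z_m]=Z\times B\Z_m$, which gives the last claim.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $K=\C^*$, with parameter $\lambda$. Suppose that $\cS_jf$ is regular for
every $j\in\Q$. Then each coefficient $f_\beta$ of least order lies in
$H_K^*(IZ)[\hbar,\hbar^{-1}]$.
\end{lemma}

\begin{proof}
Fix $j\ne0$ and $F$. Let $h$ be the coefficient of $q^{\beta+s_F(j)}$ in
$\cS_jf$. By the minimality of $|\beta|$, it vanishes on $IF'$ whenever
$\mu_{F'}(j)>\mu_F(j)$. By (M2) on $Z^\gamma$, the class $h|_{IF}$ is a
regular multiple of the product of the roots $\rho$ with $\rho(j)<0$ and
$\rho(j)-a\in\Z$. These are exactly the factors of $\Gamma_j(N_F)$ with
$c=0$. The other factors are units among regular classes. So
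$f_\beta|_{IF}(\lambda+j\hbar)$ is regular, and $f_\beta|_{IF}$ has no pole
along $\lambda=j\hbar$. Restriction to the fixed locus is an isomorphism
away from $\lambda=0$, so $f_\beta$ has no such pole either. Since $f_\beta$
is regular, only a pole along $\hbar=0$ remains.
\end{proof}

\subsection{Fourier Transformation}

Let $(X,G,L)$ satisfy $X^{ss}=X^s$, and put $Y=[X^s/G]$. The cohomology and
the series $\cJ_X$ of $X$ are taken $T$-equivariantly. Define $N_1^G(X)$ as
for a torus. Both $N_1^T(X)$ and $N_1(Y)$ map to it, and series on $Y$ will
have their exponents there.

For $g\in T$ of finite order, let $\omega_g$ be the product of the positive
roots of $G_g$, and put $\omega=\omega_1$. For any $G_g$-variety $U$ we have
$H_T^*(U)=H_{G_g}^*(U)\otimes_{H_{G_g}^*(\mathrm{pt})}\C[\ft]$. So
multiplication by $\omega_g$ is a bijection from the invariants to the
anti-invariants of the Weyl group of $G_g$. Averaging over $\cW$ and then
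restricting to $X^s$ therefore defines
\[
\kappa\colon\bigoplus_g\omega_g^{-1}H_T^*(X^g)\longrightarrow
\Big(\bigoplus_gH_T^*(X^g\cap X^s)\Big)^{\cW}=H^*(IY).
\]
The same bijection shows that
\begin{equation}\label{eq:vanish}
\kappa(h/\omega_g)=0\quad\text{if $h$ vanishes on $X^g\cap X^s$.}
\end{equation}
The map $\kappa$ is onto, by Lemma \ref{lem:kempf} and Kirwan surjectivity
\cite{Ki}. It extends to regular classes, because characters are nilpotent
on $X^s$.

For $k\in\ft_\Q$ and $g=e^{-2\pi ik}$, pairing opposite roots gives
\begin{equation}\label{eq:roots}
\Gamma_k(\fg)^{-1}=\varsigma(k)\frac{\omega(\xi+k\hbar)}{\omega_g},\qquad
\varsigma(k)=\prod_{\alpha>0}(-1)^{\lfloor\alpha(k)\rfloor}.
\end{equation}
This is the factor of the abelian/non-abelian correspondence \cite{BCK,We}.
Define the {\bf Fourier transformation} by
\[
\cF f=\sum_{k\in\ft_\Q}\kappa\big(\Gamma_k(\fg)^{-1}\cS_kf\big).
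\]
If $G=T$ acts freely on $X^s$, only integral $k$ contribute, and $\cF$ is the
transformation of \cite{Ir5}. The definition of $s_F(k)$ shows that $\cF$
commutes with $P_D$ for every $G$-line bundle $D$.

\begin{lemma}\label{lem:support}
The series $\cF\cJ_X(\bt)$ is well defined and equals $\hbar$ plus a small
series. Its exponents lie in a set which has finitely many elements below
any given order, and in which every nonzero element has positive order.
\end{lemma}

\begin{proof}
The terms are defined by Proposition \ref{prop:shift} and \eqref{eq:roots}.
A class $\beta\in N_1^T(X)$ determines $k$ by pairing with characters. Let
$h$ be the coefficient of $q^\beta$ in $\cS_k\cJ_X(\bt)$. Then $h|_F=0$ unless
$\beta-s_F(k)$ is effective. Suppose that $L'\cdot\beta<0$ for a
$T$-linearization $L'$ close to $L$. Then $h$ vanishes on every $F$ where $L'$
has nonnegative $k$-weight. By (M1) it vanishes on $X^g\cap X^s$, and it
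contributes nothing by \eqref{eq:vanish}.

The remaining $\beta$ lie in a closed cone on which $L$ is positive away from
$0$. They also lie in a lattice, because only finitely many $g\in T$ fix a
stable point. The term with $\beta=0$ is $\kappa(\cJ_X(\bt)|_{q=0})$.
\end{proof}

For $\bt\in H_G^*(X)[\hbar]$, let
$\epsilon(\bt)=\sum\epsilon_\beta(\bt)q^\beta$ be the defect of
$\cF\cJ_X(\bt)$. It depends on $L$ only through $X^s$. Its exponents are sums
of those in Lemma \ref{lem:support} and of classes of curves in $Y$, so they
have the same two properties. Let $\nu(X,G,L)$ be the least order which
occurs in $\epsilon$, with $\nu=\infty$ if $\epsilon=0$.

Let $N$ be a graded virtual $G$-bundle on $X$. Define $\cF^N$ by inserting
$\Gamma_k(N)$ into the $k$-th term of $\cF$, where the Chern roots of $N_w$
are replaced by $\rho+w\lambda$. Let $\epsilon^N(\bt)$ be the defect of
$\cF^N\cJ_X^N(\bt)$ in the $N$-twisted theory of $Y$.

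\begin{lemma}\label{lem:twist}
The series $\cF^N\cJ_X^N(\bt)$ is well defined. Its defect has no terms of
order less than $\nu(X,G,L)$, and
\[
\epsilon^N(\bt)=R\big(\epsilon(\bt)+O(\lambda^{-1})\big).
\]
\end{lemma}

\begin{proof}
Define $\Gamma_k^{\bc}(N)$ and $\cF^{\bc}$ by dividing each linear factor of
$\Gamma_k(N_w)$ by $w\lambda$. The net number of these factors in the
denominator is
$\sum_\rho\lceil\rho(k)\rceil=c_1(N_w)\cdot s_F(k)+\age_g(N_w)$. Hence
$\cF^NR=R\cF^{\bc}$. By \eqref{eq:R} we get $\epsilon^N=R\epsilon^{\bc}$,
where $\epsilon^{\bc}$ is the defect of $\cF^{\bc}\cJ_X^{\bc}(\bt)$.

Equation \eqref{eq:bernoulli} gives
$\Gamma_k^{\bc}(N)\cS_k(\Delta f)=\Delta_g\cS_kf$, where $\Delta_g$ is the
class \eqref{eq:Delta} on $X^g$, formed with the eigenvalues of $g$. By
quantum Riemann--Roch, $\cJ_X^{\bc}(\bt)=\Delta\cJ_X(\bt')$ for a small
Weyl-invariant $\bt'$. Thus
\[
\cF^{\bc}\cJ_X^{\bc}(\bt)=\Delta\,\cF\cJ_X(\bt').
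\]
This is well defined. By quantum Riemann--Roch for $Y$, it lies on the
twisted cone up to terms of order at least $\nu$. Setting $\lambda^{-1}=0$
gives $\epsilon^{\bc}=\epsilon+O(\lambda^{-1})$.
\end{proof}

\section{The Reduction Theorem}

In this section we prove that $\epsilon$ always vanishes.

\subsection{Gluing the Defects}

Let $K=\C^*$, with parameter $\lambda$. Let $G\times K$ act on a smooth
projective variety $\tX$ with ample linearization $\tL$. Assume that
$G$-semistable points are stable, and put $\tY=[\tX^s/G]$.

For $\gamma=e^{-2\pi ij}$ with $j\in\Q$, the construction of $\kappa$ gives
\[
\kappa\colon\bigoplus_g\omega_g^{-1}H_{T\times K}^*(\tX^{(g,\gamma)})
\longrightarrow H_K^*(\tY^\gamma).
\]
This map preserves regularity. Indeed, the nonzero Lie algebras of
stabilizers in $T\times K$ of stable points form finitely many rational
lines, none of which lies in $\ft$. So on the stable locus each character
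$\chi$ satisfies an equation $\prod(\chi-a_n\lambda)=0$ with $a_n\in\Q$, and
$\hbar+\chi$ divides $\prod(\hbar+a_n\lambda)$. Taking $\gamma=1$, we get a
$K$-equivariant transformation $\cF$. Lemma \ref{lem:support} holds for it
with the same proof.

A stable point gives a $K$-fixed point of $\tY$ exactly when it is fixed by
a rational cocharacter $(\sigma,1)$ of $G\times K$. This cocharacter is
unique, and we can conjugate $\sigma$ to a dominant element of $\ft_\Q$. By
Lemma \ref{lem:kempf}, the components of $\tY^K$ are therefore GIT quotients
\[
Y_i=[X_i^s/G_i].
\]
Here $X_i$ is a component of the fixed locus of $\hat\sigma_i=(\sigma_i,1)$,
and $G_i$ is the centralizer of $\sigma_i$. The normal bundle of $Y_i$ is
induced by $N_i=N_{X_i/\tX}-\fg/\fg_i$, graded by $\hat\sigma_i$. Write
$\epsilon_i$ and $\nu_i$ for the defect of $(X_i,G_i,\tL)$ and its order.

\begin{proposition}\label{prop:glue}
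Suppose that $\nu=\min_i\nu_i$ is finite. Let $\beta\in N_1^G(\tX)$ have order
$\nu$, and let $\bt\in H_{G\times K}^*(\tX)[\hbar]$. There is a class
$\delta_\beta(\bt)\in H_K^*(I\tY)[\hbar^{-1}]$, formal in $\bt$, whose
restriction to each $IY_i$ is the coefficient of $q^\beta$ in
$\epsilon_i^{N_i}(\bt|_{X_i})$.
\end{proposition}

\begin{proof}
Put $f=\cJ_{\tX}(\bt)$ and $\Phi=\cF f$. On $X_i$ we use the splitting
$\ft\oplus\fk=\ft\oplus\C\hat\sigma_i$ and expand in $\lambda^{-1}$.

First we restrict $\Phi$ to $IY_i$. By Lemma \ref{lem:loc},
$f|_{X_i}=\cJ_{X_i}^{N_i}(\bt_i)$, where $\bt_i-\bt|_{X_i}$ has positive
order. The constant summand $\fg/\fg_i$ is harmless here, since it multiplies
the correlators and the pairing by the same scalar. The input $\bt_i$ is
invariant under the Weyl group of $G_i$, because $f|_{X_i}$ is. For a
$T$-fixed component $F$ of $X_i$ we have
\[
N_{F/\tX}-\fg=(N_{F/X_i}-\fg_i)+N_i .
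\]
So, before $\kappa$ is applied, the terms of $\cF f$ restrict to the terms of
$\cF^{N_i}(f|_{X_i})$. On the sum of the terms over a $\cW$-orbit of
exponents, $\kappa$ is just restriction. Each such orbit is a union of orbits
of the Weyl group of $G_i$. Hence
\begin{equation}\label{eq:restrict}
\Phi|_{IY_i}=\cF^{N_i}\cJ_{X_i}^{N_i}(\bt_i).
\end{equation}

Next we claim that, for $j\in\Q$,
\begin{equation}\label{eq:commute}
\cS_j\Phi=\sum_{k'\in\ft_\Q}
\kappa\big(\Gamma_{k'}(\fg)^{-1}\cS_{(k',j)}f\big).
\end{equation}
It suffices to check this on each $IY_i$. Write
$(k',j)=(k,0)+j\hat\sigma_i$. Then $s_F(k',j)=s_F(k)+s_{Y_i}(j)$. A Chern
root $\rho$ of $N_{F/\tX}-\fg$ with $\hat\sigma_i$-weight $w$ contributes to
the right-hand side the factor
\[
\frac{\prod_{c\le0}(\rho+c\hbar)}{\prod_{c\le jw}(\rho+c\hbar)}\cdot
\frac{\prod_{c\le jw}(\rho+c\hbar)}{\prod_{c\le\rho(k)+jw}(\rho+c\hbar)},
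\qquad c\in\rho(k)+jw+\Z .
\]
The first fraction is its factor in $\Gamma_j(N_i)$ on the sector
$e^{-2\pi ik}$, where $a\equiv-\rho(k)$. The second is its factor in
$\Gamma_k$, with $\lambda$ replaced by $\lambda+j\hbar$. Summing as in
\eqref{eq:restrict} proves \eqref{eq:commute}. It also shows that only
finitely many orbits contribute to each coefficient. Thus every $\cS_j\Phi$
is regular, by Proposition \ref{prop:shift} for $\tX$.

Let $\delta=\sum\delta_\beta q^\beta$ be the defect of $\Phi$ on $\tY$. Then
$\Phi-\delta$ is on the cone, so its shifts are regular by Proposition
\ref{prop:shift} for $\tY$. Hence all shifts of $\delta$ are regular. Let
$n\le\infty$ be the least order in $\delta$. Since $[\delta]_+=0$, Lemma
\ref{lem:rigid} gives
\[
\delta_\beta\in\hbar^{-1}H_K^*(I\tY)[\hbar^{-1}]\qquad(|\beta|\le n).
\]
These terms therefore still have no polynomial part in $\hbar$ after
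expansion in $\lambda^{-1}$. By Lemma \ref{lem:loc},
$(\Phi-\delta)|_{IY_i}$ lies on the twisted cone. It follows that the twisted
defect of $\Phi|_{IY_i}$ agrees with $\delta|_{IY_i}$ through order $n$.

By \eqref{eq:restrict} this defect is $\epsilon_i^{N_i}(\bt_i)$. By Lemma
\ref{lem:twist} it vanishes below order $\nu$, and in order $\nu$ it agrees
with $\epsilon_i^{N_i}(\bt|_{X_i})$. Restriction to the fixed locus is
injective, so $n\ge\nu$. The proposition follows.
\end{proof}

\subsection{Master Spaces}

Let $E\ne0$ be a $G$-bundle on $X$. Take the bundle of lines
\[
\tX=\PP(E\oplus\mathcal O),\qquad H=\mathcal O(1),\qquad \tL=L+bH,
\]
and let $K$ scale $E$. Suppose that $\tL$ is ample and has no strictly
semistable points. The components with $\sigma_i=0$ are $X_0=X$ and
$X_\infty=\PP(E)$, whose quotients may be empty. Their normal bundles are
$N_0=E$, of weight $1$, and $N_\infty=H$, of weight $-1$. We have
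$\tL|_{X_0}=L$, so $Y_0=Y$. We call the other components {\bf walls}.

For $i=0,\infty$, the projective bundle formula shows that
$N_1^G(X_i)\to N_1^G(\tX)$ is injective and that
$H_{G\times K}^*(\tX)\to H_G^*(X_i)[\lambda]$ is onto.

\begin{lemma}\label{lem:degree}
Let $i\in\{0,\infty\}$, and let $\beta\in N_1^G(X_i)$ have order $\nu$ and
satisfy $c_1(N_i)\cdot\beta\ge0$. Suppose that $p\in H_K^*(\tY)$ has the
following properties.
\begin{enumerate}
\item For all $\bt$, the class $p\,\delta_\beta(\bt)$ vanishes on $IY_{i'}$
for every $i'\ne i$.
\item $p|_{Y_i}=\lambda^j$, where $j<\age(N_i)+\rank N_i^{\inv}$ on every
component of $IY_i$. Here $N_i^{\inv}$ is the part fixed by the inertia
element.
\end{enumerate}
Then $\epsilon_{i,\beta}=0$. Property $(2)$ always holds for $p=1$.
\end{lemma}

\begin{proof}
Choose $\bt$ so that $\bt|_{X_i}$ is an arbitrary input independent of
$\lambda$. By Proposition \ref{prop:glue} and Lemma \ref{lem:twist}, the
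restriction of $p\,\delta_\beta$ to a component of $IY_i$ is a nonzero
constant times
\[
\lambda^{j-c_1(N_i)\cdot\beta-\age(N_i)}
\big(\epsilon_{i,\beta}+O(\lambda^{-1})\big).
\]
It is a polynomial in $\lambda$, of degree less than $\rank N_i^{\inv}$. All
weights of $N_i$ have the same sign, so by (M2) it is divisible by the Euler
class of $N_i^{\inv}$. Hence it is zero. The last assertion holds because
$N_i\neq0$.
\end{proof}

\begin{lemma}\label{lem:descent}
Give $\PP(E)$ a linearization whose semistable locus is the preimage of
$X^s$. If its defect vanishes, then so does the defect of $X$.
\end{lemma}

\begin{proof}
Otherwise choose $\beta$ of least order with $\epsilon_\beta\ne0$. Either
$\beta=0$ or $L\cdot\beta>0$. So after tensoring $E$ with a power of $L$ we
may assume $c_1(E)\cdot\beta\ge0$. For small $b>0$, the semistable locus of
$\tX$ is the preimage of $X^s$, and there are no walls. Lemma
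\ref{lem:degree} with $i=0$ and $p=1$ gives a contradiction.
\end{proof}

Now let $E=V$ be a representation, so that $\tX=X\times\PP(V\oplus\C)$. Call
$L$ {\bf generic} if no $\mu_F$, for $F\subset X^T$, vanishes on any of the
finitely many nonzero Lie algebras of $T$-stabilizers in $\tX$.

If $L$ is generic and $b$ is large, then $\tL$ has no strictly semistable
points. Otherwise there is a semistable point with a reductive stabilizer of
positive dimension. After conjugation its $T$-stabilizer has positive
dimension, and the weight of $\tL$ vanishes on the Lie algebra. This weight
is the restriction of $\mu_F+b\chi$, for some $F$ and one of the finitely
many weights $\chi$ of $H$. It can vanish for only finitely many $b$.

We take $b$ so large that the semistable locus no longer depends on it. By
the Hilbert--Mumford criterion, stable points of $X_\infty=X\times\PP(V)$ then
project to semistable points of $\PP(V)$.

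A wall has the form $X'\times\PP(U)$, where $X'$ is a component of
$X^{\sigma_i}$ and $U\subset V\oplus\C$ is a weight space of $\hat\sigma_i$.
Since the wall has stable points, $\sigma_i$ acts on it nontrivially. This
forces
\begin{equation}\label{eq:wall}
U=V_{-1}\oplus\C,\qquad V_{-1}=\{v\in V:\sigma_iv=-v\}\ne0 .
\end{equation}

\subsection{Tori}

Put $\PP^1_\chi=\PP(\C_\chi\oplus\C)$. We say that a $T$-variety has {\bf type}
$m$ if it is a product
$X'\times\PP^1_{\chi_1}\times\dots\times\PP^1_{\chi_m}$, and an
$m$-dimensional subtorus $C\subset T$ acts trivially on $X'$. Every variety
has type $0$.

\begin{lemma}\label{lem:base}
If $G=T$ has rank $r$ and $X$ has type $r$, then $\epsilon=0$.
\end{lemma}

\begin{proof}
We may assume $Y\ne\emptyset$. Then the $\chi_j$ are independent,
$X^s=X'\times(\C^*)^r$, and $Y=X'\times B\Pi$ with $\Pi=\bigcap\ker\chi_j$. We
have $H^*(IY)=H^*(X')\otimes\C[\Pi]$. A correlator of $Y$ with sectors
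$g_1,\dots,g_n$ is $|\Pi|^{-1}$ times the correlator of $X'$ if
$\prod g_j=1$, and is zero otherwise \cite{JK}. So a series is on the cone of
$Y$ if each character of $\Pi$ maps it to the cone of $X'$.

Let $f$ be the product of $\cJ_{X'}(\tau)$, for $\tau\in H^*(X')$, with the
small equivariant $J$-functions of the $\PP^1_{\chi_j}$. It is on the cone of
$X$ \cite{Br}. Let $\ell_j$ be the class of $\PP^1_{\chi_j}$. On
$F=X'\times\{0\}$, the $j$-th factor is
\[
\sum_{d\ge0}\frac{q^{d\ell_j}}{d!\,\hbar^d\prod_{c=1}^d(\chi_j+c\hbar)} .
\]
The map $\kappa$ restricts to $F$ and sets $\xi=0$. Let $k_j$ be the basis
dual to the $\chi_j$, and put $g_j=e^{-2\pi ik_j}\in\Pi$. Only
$k=\sum n_jk_j$ with $n_j\in\Z$ contribute. Under $\kappa\,\cS_k$ the
coefficient above becomes $1/(d!\,(d+n_j)!\,\hbar^{2d+n_j})$, or zero if
$d+n_j<0$. Therefore
\[
\cF f=\cJ_{X'}(\tau)\exp\Big(\frac1\hbar\sum_j
\big(q^{s_F(k_j)}g_j+q^{\ell_j-s_F(k_j)}g_j^{-1}\big)\Big).
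\]
By the string equation this is on the cone of $Y$.

The ring $H_T^*(X)$ is generated over $H^*(X')$ by classes of line bundles.
So we can choose operators $P_\alpha$ as in (C2) for which the classes
$\hbar^{-1}P_\alpha f|_{q=\tau=0}$ form a basis of $H_T^*(X)[\hbar]$ over $\C$.
Then $\exp(\sum x_\alpha P_\alpha/\hbar)f|_{\tau=0}$ equals $\cJ_X(\bt)$ after
an invertible formal change of variables. Since $\cF$ commutes with the
$P_\alpha$, property (C2) for $Y$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:torus}
If $G=T$, then $\epsilon=0$.
\end{proposition}

\begin{proof}
We use descending induction on the type $m$, starting from Lemma
\ref{lem:base}. If $m<\rank T$, choose a nonzero character $\chi$ which is
trivial on $C$. Perturb $L$ by a small rational character, so that it is
generic for both $V=\C_\chi$ and $V=\C_{-\chi}$. This does not change
$\epsilon$. Suppose that $\epsilon_\beta\ne0$, with $\beta$ of least order.
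Choose the sign of $\chi$ so that $\chi\cdot\beta\ge0$, and take $V=\C_\chi$
and $b$ large. Then $Y_\infty$ is empty.

By \eqref{eq:wall}, a wall has $\chi(\sigma_i)=-1$. It is the product of a
component of $(X')^{\sigma_i}$, some of the $\PP^1_{\chi_j}$, and
$\PP^1_\chi$. The torus generated by $C$ and $\sigma_i$ has dimension $m+1$
and acts trivially on the first factor. It has finite stabilizers at stable
points, so all $m+1$ projective lines are present. Thus the walls have type
$m+1$, and their defects vanish. Lemma \ref{lem:degree} with $i=0$ and $p=1$
gives $\epsilon_\beta=0$, a contradiction.
\end{proof}

\subsection{Reductive Groups}

\begin{theorem}\label{thm:reduction}
Let a connected reductive group $G$ act on a smooth projective variety $X$,
with an ample linearization such that $X^{ss}=X^s$. Then, for
$\bt\in H_G^*(X)[\hbar]$, the series $\cF\cJ_X(\bt)$ lies on the Givental cone
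of $Y=[X^s/G]$. For any graded virtual $G$-bundle $N$, the series
$\cF^N\cJ_X^N(\bt)$ lies on the $N$-twisted cone of $Y$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:twist} it suffices to prove the first assertion. We use
induction on $\dim G$. By Proposition \ref{prop:torus} we may assume that
$V=[\fg,\fg]$ has rank $r>0$.

Let $\mathrm{Fl}$ be the variety of complete flags in a faithful
representation of $G$. By repeated use of Lemma \ref{lem:descent}, we may
replace $X$ by $X\times\mathrm{Fl}$. At each $T$-fixed flag the weights of the
tautological line bundles span $\ft_\Q^*$. So we can perturb $L$ to be generic
for $V$. Form the master space with $b$ large. By \eqref{eq:wall} the group
$G_i$ of a wall is a proper Levi subgroup, so the walls have no defect.
Suppose that $\nu=\min(\nu_0,\nu_\infty)$ is finite.

By Chevalley's theorem, $\C[V]^G$ has $r$ homogeneous generators. They have no
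common zero on $X_\infty^s$, so $c_1(H)^r=0$ on $Y_\infty$. Hence the class
\[
p=([Y_\infty]+\lambda)^r
\]
vanishes on $Y_\infty$ and restricts to $\lambda^r$ on $Y_0$. As $V$ is
self-dual, $c_1(V)=0$, and on every sector
\[
\age(V)+\rank V^{\inv}\ge\tfrac12\dim V>r .
\]
Lemma \ref{lem:degree} with $i=0$ now shows that $\nu_0>\nu$.

Therefore $\nu=\nu_\infty$, and every $\delta_\beta$ of order $\nu$ vanishes on
$IY_0$. Choose $\beta$ of order $\nu$ with $\epsilon_{\infty,\beta}\ne0$. The
defect $\epsilon_\infty$ does not change when $b$ increases. So
$(L+b'H)\cdot\beta\ge0$ for all $b'\ge b$, and $H\cdot\beta\ge0$. Lemma
\ref{lem:degree} with $i=\infty$ and $p=1$ gives a contradiction.
\end{proof}

\begin{remark}
If $G$ acts freely on $X^s$, then $\bt\mapsto[\cF\cJ_X(\bt)]_+-\hbar$ is a
formal submersion, by Kirwan surjectivity. So the theorem gives the whole cone
of $Y$, and with it all genus zero descendant invariants.
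\end{remark}

\section{Equivariant Floer Theory}

\subsection{Construction}

We keep the assumptions of Theorem \ref{thm:reduction}. Let
$\LL\subset N_1^T(X)$ be the lattice of classes which are integral on all
$T$-line bundles. Put $\LL_X=\LL\cap N_1(X)$. Let $\LL_0$ and $\overline\LL$ be
the kernel and the image of $\LL\to N_1^G(X)$. Put
\[
\cA=\{M_X(0)\phi:\ \phi\in H_T^*(X)[\hbar]\{q\}\text{ has exponents in }
\LL_X\}.
\]
This is the small $T$-equivariant quantum $D$-module of $X$. It takes the
place of the semi-infinite cohomology of polynomial loops in \cite{Ir1}.

A class $\beta\in\LL$ determines an integral cocharacter $k$, and we put
\[
\bS^\beta=\varsigma(k)\,q^\beta\cS_{-k}.
\]
By Proposition \ref{prop:shift} this preserves $\cA$. For integral $k$ and
rational $k'$ we have $\cS_{k'}\cS_k=\cS_{k'+k}$ and
$\varsigma(k'+k)=\varsigma(k')\varsigma(k)$. So $\LL$ acts on $\cA$. This action
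plays the role of the covering transformations in \cite{Ir1}. Let
$\mathcal R\subset\cA$ be spanned by the elements
\[
f-\sgn(u)\,uf\quad(u\in\cW),\qquad f-\bS^\beta f\quad(\beta\in\LL_0).
\]

Write $\ord$ for the least order in a series. For $k\in\ft_\Q$ put
\[
v_k(f)=\ord\cS_kf=\min_F\big(\ord f|_F+\mu_F(k)\big).
\]
This is the analogue of the action filtration for the Hamiltonian which
generates $k$. Let $\cA_{\ge n}$ be the sum of the subspaces $\{v_k\ge n\}$ over
all $k\in\ft_\Q$. Define $\cA_{>n}$ in the same way.

The filtration is discrete. By linear programming duality, $\sup_kv_k(f)$ is
the minimum of $\sum a_F\ord f|_F$ over the fixed rational polytope
\[
\Big\{a_F\ge0,\quad \sum a_F=1,\quad \sum a_F\mu_F=0\Big\}.
\]
If it is finite, it is attained at a rational $k$. It then lies in
$\frac1m\Z$, where $m$ is independent of $f$.

\begin{definition}
The {\bf equivariant Floer cohomology} of $(X,G,L)$ is
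\[
FH^*=\varprojlim_n\ \cA/(\cA_{\ge n}+\mathcal R).
\]
\end{definition}

Let $\Lambda\subset\C[\hbar]\{q\}$ be the ring of series with exponents in
$\overline\LL$. The operator $\bS^\beta$ preserves $\mathcal R$ and raises the
filtration by $|\beta|$. So $\Lambda$ acts on $FH^*$ by
$q^\beta\mapsto\bS^\beta$. For a $G$-line bundle $D$, the operator $P_D$
preserves $\mathcal R$ and the filtration, and
$[P_D,\bS^\beta]=\hbar(D\cdot\beta)\bS^\beta$. Thus $FH^*$ is a $D$-module.

Define the {\bf localization map} by
\[
\Xi(f)=\cF(f/\omega)=\sum_{k\in\ft_\Q}\varsigma(k)\,
\kappa\big(\omega_g^{-1}\cS_kf\big),\qquad g=e^{-2\pi ik}.
\]
It is defined on $\cA$ by Lemma \ref{lem:support}, whose proof applies to these
terms as well. It commutes with $P_D$, satisfies $\Xi\bS^\beta=q^\beta\Xi$, and
vanishes on $\mathcal R$.

\subsection{Quantum $D$-modules and Equivariant Floer Theory}

If $v_k(f)\ge n$, the {\bf symbol} of $f$ at $(k,n)$ is the part of order $n$ of
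$\varsigma(k)\omega_g^{-1}\cS_kf$, with exponents mapped to $N_1^G(X)$.

\begin{lemma}\label{lem:symbol}
If $v_k(f)\ge n$, then $\Xi(f)$ is the image of this symbol under $\kappa$, plus
terms of order greater than $n$. In particular $\Xi$ induces a filtered map on
$FH^*$.
\end{lemma}

\begin{proof}
Let $k'\ne k$. A coefficient of order at most $n$ in $\cS_{k'}f$ vanishes on
every $F$ with $\mu_F(k'-k)>0$. By (M1) it vanishes on the stable locus. By
\eqref{eq:vanish} it does not contribute.
\end{proof}

Let $g=e^{-2\pi ik}$ and let $U$ be a component of $X^g$. For $F\subset U$, the
coset $s_F(k)+\LL$ depends only on $(g,U)$, since it records the eigenvalues of
$g$ on line bundles along $U$. Let $\LL(g,U)$ be its image in $N_1^G(X)$. The
components $Y'$ of $IY$ correspond to the Weyl orbits of pairs $(g,U)$ such
that $U$ meets $X^s$. So each of them determines a coset $\LL(Y')$ of
$\overline\LL$.

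\begin{proposition}\label{prop:gr}
The map $\Xi$ induces an isomorphism
\[
\mathrm{gr}_n=\frac{\cA_{\ge n}+\mathcal R}{\cA_{>n}+\mathcal R}
\ \cong\ \bigoplus_{Y'}\ \bigoplus_{\beta\in\LL(Y'),\,|\beta|=n}
q^\beta H^*(Y')[\hbar].
\]
\end{proposition}

\begin{proof}
Put
\[
\Sigma_n=\bigoplus_{(g,U)}\ \bigoplus_{\beta\in\LL(g,U),\,|\beta|=n}
q^\beta\omega_g^{-1}H_T^*(U)[\hbar].
\]
Fix $k$, and apply Proposition \ref{prop:shift}(2), separating exponents by
their cosets modulo $\LL_X$. We see that the leading term of $\cS_kf$
identifies $\{v_k\ge n\}/\{v_k>n\}$ with the sum of the spaces
$q^\beta H_T^*(U)[\hbar]$. Here $U$ runs over the components of $X^g$, and
$\beta\in s_F(k)+\LL_X$ has order $n$, with $F\subset U$. Take the direct sum
over $k$. The group $\LL_0$ permutes the summands freely, and the symbol
identifies the coinvariants with $\Sigma_n$. Hence there is a surjection
\[
\theta\colon\Sigma_n\longrightarrow\mathrm{gr}_n
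\]
which sends the symbol of $f$ to $f$. By Lemma \ref{lem:symbol},
$\Xi\circ\theta=\kappa$, and $\kappa(\Sigma_n)$ is the right-hand side of the
proposition. It remains to show that $\theta$ vanishes on $\ker\kappa$.

We make two observations. First, $\theta$ is $\cW$-invariant. Indeed, by
\eqref{eq:roots}, the symbol of $\sgn(u)uf$ at $uk$ is $u$ applied to the
symbol of $f$ at $k$.

Second, $\theta(q^\beta h/\omega_g)=0$ if there is an $l\in\ft_\Q$ such that
$h$ vanishes on every $F$ with $\mu_F(l)\le0$. To see this, choose $k$ and $f$
such that $\cS_kf$ has a single term of order $n$, giving this symbol. Then
$\ord f|_F+\mu_F(k)\ge n$, with equality only if $\mu_F(l)>0$. Thus
$v_{k+sl}(f)>n$ for small rational $s>0$.

Now take an element of $\ker\kappa$. By the first observation we may replace it
by its Weyl average. Each coefficient $h'$ then lies in $H_{G_g}^*(U)[\hbar]$
and vanishes on $U\cap X^s$. By Lemma \ref{lem:kempf}, this is the
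$G_g$-semistable locus of $U$. We describe such classes as in
\cite{Bri,TW}. The unstable locus is covered by finitely many proper maps
\[
G_g\times_{B_l}U_l\longrightarrow U,\qquad
U_l=\{x\in U:\mu(x,-l)<0\},
\]
where $B_l\supset T$ is a Borel subgroup of $G_g$ preserving the closed set
$U_l$. The Hodge structure on $H_{G_g}^*(U)$ is pure, and a proper surjection
is onto on the lowest weight part of Borel--Moore homology \cite[\S8.2]{De}.
So $h'$ is a sum of push-forwards along these maps. Integration over
$G_g/B_l$ gives
\[
h'=\sum_l\sum_u u(h_l/\omega_g),
\]
where $u$ runs over the Weyl group of $G_g$, and $h_l\in H_T^*(U)[\hbar]$ is
supported on $U_l$. Every fixed component which meets $U_l$ has $\mu_F(l)>0$.
The two observations give $\theta(q^\beta h')=0$.
\end{proof}

By Theorem \ref{thm:reduction}, $\cF\cJ_X(0)$ is a point on the cone of $Y$. Let
$\tau\in H^*(IY)\{q\}$ be the parameter of its tangent space, as in (C1). It has
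positive order, and we call it the {\bf mirror map}.

\begin{theorem}\label{thm:main}
Let a connected reductive group $G$ act on a smooth projective variety $X$,
with an ample linearization such that $X^{ss}=X^s$, and let $Y=[X^s/G]$. Then
$FH^*$ is a free $\Lambda$-module of rank $\dim H^*(IY)$. The map
$M_Y(\tau)^{-1}\Xi$ is an isomorphism of $D$-modules
\[
FH^*\otimes_\Lambda\C[\hbar]\{q\}\ \cong\ H^*(IY)[\hbar]\{q\}
\]
onto the quantum $D$-module of $Y$ pulled back by $\tau$. The extension of
scalars allows all exponents in $N_1^G(X)$.
\end{theorem}

\begin{proof}
For $f\in\cA$, the Weyl average of $f/\omega$ is $M_X(0)\phi$, where $\phi$ has
coefficients in $H_G^*(X)[\hbar]$. So $\Xi(f)$ is the derivative of
$\cF\cJ_X(\bt)$ at $\bt=0$ in the direction $\phi$. By Theorem
\ref{thm:reduction} and (C1), $M_Y(\tau)^{-1}\Xi(f)$ has coefficients which are
polynomial in $\hbar$. This passes to the completion $FH^*$. The map is
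$\Lambda$-linear, and by (C1) it carries $P_D$ to the quantum connection.

Choose a basis $\phi_a$ of $H^*(IY)$ in which each element is supported on one
component $Y'$, and choose $\beta_a\in\LL(Y')$. By Proposition \ref{prop:gr}
there are elements $e_a\in FH^*$, in filtration level $|\beta_a|$, with
\[
\Xi(e_a)=q^{\beta_a}(\phi_a+\text{terms of positive order}).
\]
By the same proposition, the $\bS^\beta e_a$ with $\beta\in\overline\LL$ form a
$\C[\hbar]$-basis of $\bigoplus_n\mathrm{gr}_n$. The filtration of $FH^*$ is
discrete, exhaustive and complete, so the $e_a$ form a $\Lambda$-basis.
Finally, $M_Y(\tau)$ is the identity plus terms of positive order. So the
elements $M_Y(\tau)^{-1}\Xi(e_a)$ form a basis of $H^*(IY)[\hbar]\{q\}$.
\end{proof}

\begin{remark}
As in \cite{Ir1}, a Birkhoff factorization of the matrix
$(q^{-\beta_a}\Xi(e_a))$ computes $M_Y(\tau)$, and hence $\tau$. The pairing
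$(\Xi(f)(-\hbar),\Xi(f')(\hbar))$ is polynomial in $\hbar$ by unitarity. In the
resulting frame it is the orbifold Poincar\'e pairing of $Y$.
\end{remark}

\section{Examples}

We first return to the setting of \cite{Ir1}. Let $V$ be a representation of
$G$ with no nonconstant invariant functions. Let $\chi$ be a character for
which semistable points of $V$ are stable. Take $X=\PP(V\oplus\C)$ and
$L=\chi+bH$ with $b$ large. Then $X^s=V^s(\chi)$.

Since $b$ can be increased, all exponents in the Fourier transform satisfy
$H\cdot\beta\ge0$, while curves in $Y$ satisfy $H\cdot\beta=0$. So we may discard
the terms with $H\cdot\beta>0$. The map $\kappa$ factors through restriction to
the origin of $V$. For a graded virtual representation $N$, Theorem
\ref{thm:reduction} therefore says that
\[
\hbar\sum_kq^k\,\kappa\,\Gamma_k(V-\fg+N)
\]
lies on the $N$-twisted cone of $Y$. This recovers the known quasimap
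$I$-function \cite{CCK,We,Zh}. For a toric superspace $(X_\Sigma,\mathcal V)$,
take $N=-\mathcal V$ with weight $-1$. The series is then $\hbar$ times the
image of the Floer fundamental cycle under the map $\Xi$ of \cite{Ir1}. The
$D$-module which that image generates is the tangent space to the cone. With
$\lambda$ inverted, this is the isomorphism of \cite{Ir1,Ir2}.

Next let $X$ be arbitrary, and suppose that both $G$ and $T$ act freely on
their semistable loci, with quotients $Y_G$ and $Y_T$. For
$\tau,\phi\in H_G^*(X)$, equation \eqref{eq:roots} gives, on $X^s/T$,
\[
\omega\,\partial_\phi\cF_G\cJ_X(\tau)=
\partial_{\omega\phi}\cF_T\cJ_X(\tau)\Big|_{q^\beta\mapsto\varsigma(k)q^\beta}.
\]
Here $k$ is the cocharacter of $\beta$, and the exponents are then mapped to
$N_1^G(X)$. Restriction to $X^s/T$ identifies the anti-invariant part of
$H^*(Y_T)$ with $\omega H^*(Y_G)$ \cite{Bri}. By Theorem \ref{thm:reduction} and
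Kirwan surjectivity, the vectors on the left span $\omega$ times a tangent space
to the cone of $Y_G$. Those on the right span the anti-invariant part of a
specialized tangent space to the cone of $Y_T$. Thus, along the two mirror
maps, the big quantum $D$-module of $Y_G$ is the anti-invariant part of that of
$Y_T$. This is the $D$-module form of the abelian/non-abelian correspondence
proposed in \cite{BCK,CKS}, for every smooth projective $X$.

\end{document}
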